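# Optimal Downward-Closed Prophet Inequalities against an Almighty Adversary

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a prophet inequality, independent values arrive one by one, and a decision maker irrevocably selects a feasible set. For arbitrary downward-closed constraints, the known polylogarithmic guarantees assume that the arrival order does not depend on values that are yet to arrive. We remove this assumption. In our setting the order is chosen by an *almighty* adversary, who sees all the values and all the coins of the algorithm.

We determine the optimal competitive ratio against this adversary, including its leading constant. With $n$ agents it is $(1+o(1))\frac{\ln\ln n}{\ln n}$ for binary values and $(2+o(1))\frac{\ln\ln n}{\ln^2 n}$ for general values. No algorithm does better even when the order is fixed and known in advance. Our algorithms are deterministic: they fix one threshold and a subfamily of the feasible sets, and then accept greedily. The guarantee extends to monotone subadditive objectives, and it yields posted-price mechanisms whose welfare and revenue guarantees hold however the buyers time their arrivals.

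**Keywords:** Prophet inequality; Almighty adversary; Downward-closed constraints; Posted prices

## 1 Introduction

Suppose that $n$ agents approach a seller one at a time. Agent $i$ has a value $v_i$, drawn independently from a known distribution. On seeing it, the seller must either serve the agent or lose her. The set of served agents must belong to a given family $\mathcal F$, and the seller is compared with a prophet who sees all values and serves the best feasible set. When only one agent can be served, a single threshold obtains half of the prophet's expected value, and this is optimal [KS77, SC84].

Two features determine how hard the problem is: the structure of $\mathcal F$, and the power of whoever chooses the order.

*Downward-closed constraints.* The weakest natural assumption is that every subset of a feasible set is feasible. In this generality a logarithmic loss is unavoidable, up to a $\log\log n$ factor, even for binary values [BIK07]. Rubinstein [Rub16] obtained competitive ratios of $\Omega(1/\log n)$ for binary values and $\Omega(1/(\log n\log r))$ for general values, where $r$ is the largest size of a feasible set. His algorithm tracks the probability that the remaining agents can complete a good solution. Its analysis needs the unseen values to be independent of the history.

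*The almighty adversary.* This adversary observes every value and every coin of the algorithm, and only then chooses the order [FSZ16]. An early arrival may therefore have been placed early precisely because it conflicts with what comes later. Constant ratios against this adversary are known for structured constraints, such as matroids, matchings and knapsacks [FSZ16, ABHM26]. Their proofs rely on that structure.

**Arbitrary constraints in an arbitrary order.** We study the two hardest cases together. As far as we know, no polylogarithmic guarantee was available for arbitrary downward-closed constraints against the almighty adversary. We show that one exists, and that in the worst case over instances the adversary's extra power does not even change the leading constant. Two situations in which such a guarantee is needed are the following.

*Strategic timing.* Buyers know their values, and may have information about their rivals, when they decide how early to show up. The order is then a function of the values.

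*Public rules.* A platform that must publish its allocation rule cannot rely on hidden randomness. Whoever schedules the requests can predict its response to each of them.

### 1.1 Our Model

The values $v_1,\dots,v_n$ are independent and non-negative, with known distributions and finite means. The family $\mathcal F\subseteq 2^{[n]}$ is downward-closed, and its *rank* $r\ge1$ is the largest size of a member. The benchmark is
$$\mathrm{OPT}=\mathbb E\Big[\max_{S\in\mathcal F}\sum_{i\in S}v_i\Big].$$

An algorithm learns the identity and the value of an agent when she arrives. Let $\mathrm{ALG}(\mathbf v,\sigma)$ be the total value that it accepts under the order $\sigma$. The algorithm has *competitive ratio $\rho$ against the almighty adversary* if
$$\mathbb E\big[\min_\sigma \mathrm{ALG}(\mathbf v,\sigma)\big]\ \ge\ \rho\cdot \mathrm{OPT},$$
where the expectation is over the values and the coins. Note that the minimum is inside the expectation.

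A *greedy algorithm* is specified by a threshold $\tau>0$ and a non-empty downward-closed family $\mathcal G\subseteq\mathcal F$. It accepts an agent if her value exceeds $\tau$ and the accepted set remains in $\mathcal G$. For a set $R$, let
$$g(\mathcal G,R)=\min\{|B| : B\text{ is an inclusion-maximal member of }\{J\in\mathcal G: J\subseteq R\}\}.$$
Let $R$ be the set of agents above the threshold. In every order, the greedy algorithm ends with such a maximal member, because $\mathcal G$ is downward-closed. It therefore accepts at least $g(\mathcal G,R)$ agents.

We place no bound on the time needed to compute $\mathcal G$. All $o(1)$ terms tend to zero as $n\to\infty$, uniformly over instances.

### 1.2 Our Results and Techniques

Table 1 summarizes our bounds on the competitive ratio, with theorem numbers in parentheses. The lower bounds hold against the almighty adversary. The upper bounds hold already for a fixed, known order.

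| Values | Lower bound | Upper bound |
|---|---|---|
| Binary | $(1-o(1))\frac{\ln\ln n}{\ln n}$ (2.5) | $(1+o(1))\frac{\ln\ln n}{\ln n}$ (2.6, from [BIK07]) |
| General | $(2-o(1))\frac{\ln\ln n}{\ln^2 n}$ (3.1) | $(2+o(1))\frac{\ln\ln n}{\ln^2 n}$ (3.3) |
| General, rank $\le n^\theta$ | $\frac{1-o(1)}{\theta-\theta^2/2}\cdot\frac{\ln\ln n}{\ln^2 n}$ (3.1) | $\frac{1+o(1)}{\theta-\theta^2/2}\cdot\frac{\ln\ln n}{\ln^2 n}$ (3.3) |

*Table 1: Results for downward-closed constraints. Here $\theta\in(0,1]$ is a constant.*

**Binary values.**

**Theorem [binary, positive result]:** For every downward-closed constraint, some greedy algorithm has competitive ratio $(1-o(1))\frac{\ln\ln n}{\ln n}$ against the almighty adversary.

The adversary wins if he can lead the algorithm to a small set that no active agent extends. We delete from $\mathcal F$ every small set whose extensions have little total weight, and show that something survives. If each surviving small set has many possible extensions, a union bound over all these sets defeats the adversary.

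This argument alone loses a factor of $\ln\ln n$, since some surviving set may have too few extensions for the union bound. In that case the extensions of this set form a small pool of agents that is still rich in feasible sets. We move to the pool, without accepting the set that led to it, and repeat the deletion there. Inside the pool the adversary has far fewer choices, and the union bound succeeds.

**General values.**

**Theorem [general, positive result]:** For every downward-closed constraint, some greedy algorithm has competitive ratio $(2-o(1))\frac{\ln\ln n}{\ln^2 n}$ against the almighty adversary. The same ratio is attainable for monotone subadditive objectives.

We apply the binary result at every threshold and keep the best one. The binary guarantee improves when the prophet selects many agents, and this is the source of the constant $2$.

**Theorem [general, negative result]:** No algorithm has a competitive ratio better than $(2+o(1))\frac{\ln\ln n}{\ln^2 n}$, even for a fixed, known order.

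We include this result to show that the constant is exact. The instance follows the layered constructions of [RS26, Zha26]. Light agents arrive first, and accepting them commits the algorithm to information about the heavy agents that it will use later.

**Implications to mechanism design.** In Section 4 we turn the greedy algorithms into truthful posted-price mechanisms. They obtain the same fraction of the optimal welfare or, for regular distributions, of the optimal revenue.

### 1.3 Related Work

Following [Rub16], Rubinstein and Singla [RS26] showed that general values force a loss of $\Omega((\log n/\log\log n)^2)$ for a fixed order. Zhang [Zha26] has since given tight bounds for the standard model, with a hard instance whose layers are tied together by codes. Rubinstein and Singla [RS17] introduced prophet inequalities with subadditive objectives, and gave an algorithm that loses a factor of $O(\log n\log^2 r)$.

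Thresholds combined with a restricted feasible family go back to the order-oblivious mechanisms of Chawla et al. [CHMS10] and to greedy online contention resolution [FSZ16]. For matroids, the optimal ratio $1/2$ [KW12] was recently attained by algorithms of this form [KP26], even against the almighty adversary [ABHM26]. Such algorithms also underlie delegation mechanisms [BD21].

Several of our ingredients are borrowed. Reducing general values to binary ones by thresholds, and handling rare large values by a single choice, follows [Rub16]. The deletion step is a weighted form of passing to a subgraph of large minimum degree. Using a small set to point to a small pool is the idea behind the container method [KW82, BMS15, ST15]. The peeling argument for subadditive functions is in the spirit of [Dob07]. The way our hard instance divides bits among layers resembles priority encoding [ABELS96].

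## 2 Prophet Inequalities for Binary Values

We work in a slightly more general setting, which is needed for subadditive objectives. Agent $i$ has a finite set $\Omega_i$ of *outcomes*, and these sets are disjoint. Independently of the others, she produces at most one outcome, and she produces $e\in\Omega_i$ with probability $p_e>0$. Let $R$ be the set of produced outcomes.

The family $\mathcal F$ is a non-empty downward-closed family of sets of outcomes, each with at most one outcome per agent. Binary values are the case $|\Omega_i|\le1$. Let
$$m=\mathbb E\big[\max\{|J|:J\in\mathcal F,\ J\subseteq R\}\big].$$

**Theorem 2.1.** *For every $\varepsilon\in(0,1/4)$ there is an $L_0$ with the following property. If $L\ge L_0$ and $L\ge\ln\frac{n}{\max\{m,1\}}$, then some non-empty downward-closed $\mathcal G\subseteq\mathcal F$ satisfies*
$$\mathbb E[g(\mathcal G,R)]\ \ge\ (1-4\varepsilon)\,\frac{m\ln L}{L}.$$

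To describe $\mathcal G$, set
$$\lambda=L^{1-\varepsilon},\qquad H=m\ln\lambda,\qquad \kappa=(1-2\varepsilon)\frac HL,\qquad Q(M)=\kappa\ln\frac{e\lambda M}{\kappa}.$$
A set is *small* if its size is at most $\kappa$. The *mass* of a set $U$ of outcomes is $p(U)=\sum_{e\in U}p_e$, and the mass of a family is the mass of its union. Thus $\mathcal F$ has mass at most $n$. The *weight* of a set is $w(J)=\prod_{e\in J}\lambda p_e$.

For a downward-closed family $\mathcal G$ and $B\in\mathcal G$, define
$$U_{\mathcal G}(B)=\{e\notin B: B\cup\{e\}\in\mathcal G\},\qquad Z_{\mathcal G}(B)=\sum_{J\in\mathcal G,\ J\supseteq B}w(J\setminus B).$$
Every set $J\setminus B$ in this sum is contained in $U_{\mathcal G}(B)$. Hence
$$Z_{\mathcal G}(B)\le\prod_{e\in U_{\mathcal G}(B)}(1+\lambda p_e)\le \exp\big(\lambda\, p(U_{\mathcal G}(B))\big).\tag{1}$$

**Algorithm** ($\mathrm{Prune}(\mathcal H,M)$).
- Set $\zeta=Z_{\mathcal H}(\emptyset)\,e^{-Q(M)}$ and $\mathcal G=\mathcal H$.
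- While some small $B\in\mathcal G$ has $Z_{\mathcal G}(B)<\zeta$, delete $B$ and all its supersets from $\mathcal G$.
- Return $\mathcal G$.

**Algorithm** (construction of $\mathcal G$).
- If $\kappa<1$, return $\mathcal F$.
- Let $\mathcal G_1=\mathrm{Prune}(\mathcal F,n)$. If every small $B\in\mathcal G_1$ has $p(U_{\mathcal G_1}(B))\ge H$, return $\mathcal G_1$.
- Otherwise, choose a small $B_0\in\mathcal G_1$ with $p(U_{\mathcal G_1}(B_0))<H$. Let $\mathcal H=\{J\setminus B_0: J\in\mathcal G_1,\ J\supseteq B_0\}$, and return $\mathcal G_2=\mathrm{Prune}(\mathcal H,H)$.

The analysis uses three lemmas. In all of them we assume $1\le\kappa\le M$.

**Lemma 2.2.** *In a family of mass at most $M$, the small sets have total weight at most $e^{Q(M)}$.*

*Proof.* Let $U$ be the union of the family, and let $x=\kappa/(\lambda M)\le1$. Then
$$\sum_{B\subseteq U,\ |B|\le\kappa}w(B)\ \le\ x^{-\kappa}\sum_{B\subseteq U}x^{|B|}w(B)\ \le\ x^{-\kappa}e^{x\lambda M}=e^{Q(M)}.\qquad\square$$

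**Lemma 2.3.** *Let $\mathcal H$ be a non-empty downward-closed family of mass at most $M$. Then $\mathcal G=\mathrm{Prune}(\mathcal H,M)$ is non-empty and downward-closed, and every small $B\in\mathcal G$ satisfies $Z_{\mathcal G}(B)\ge Z_{\mathcal H}(\emptyset)e^{-Q(M)}$.*

*Proof.* Deleting a set together with its supersets keeps a family downward-closed, and the inequality is the stopping condition. It remains to show that $\mathcal G$ is non-empty.

The step that deletes $B$ removes sets of total weight $w(B)Z_{\mathcal G}(B)<\zeta\,w(B)$. Each small set starts at most one step. By Lemma 2.2, the total deleted weight is less than $\zeta e^{Q(M)}=Z_{\mathcal H}(\emptyset)$, which is the total weight of $\mathcal H$. $\square$

**Lemma 2.4.** *Let $\mathcal G\subseteq\mathcal F$ be a non-empty downward-closed family of mass at most $M$. If $p(U_{\mathcal G}(B))\ge a$ for every small $B\in\mathcal G$, then $\Pr[g(\mathcal G,R)\le\kappa]\le e^{Q(M)-a}$.*

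*Proof.* If $g(\mathcal G,R)\le\kappa$, then some small $B\in\mathcal G$ satisfies $B\subseteq R$ and $R\cap U_{\mathcal G}(B)=\emptyset$. Feasible sets have at most one outcome per agent, so no agent has outcomes in both $B$ and $U_{\mathcal G}(B)$. For a fixed $B$, the probability of this event is therefore
$$\prod_{e\in B}p_e\cdot\prod_{i=1}^n\big(1-p(U_{\mathcal G}(B)\cap\Omega_i)\big)\ \le\ w(B)\,e^{-a}.$$
Summing over $B$ and applying Lemma 2.2 completes the proof. $\square$

*Proof of Theorem 2.1.* We show that $\mathbb E[g(\mathcal G,R)]\ge(1-\varepsilon)\kappa$. This suffices, since $(1-\varepsilon)^2(1-2\varepsilon)\ge1-4\varepsilon$.

Write $\kappa=\delta m$, where $\delta=(1-2\varepsilon)\ln\lambda/L$. For large $L$ we have $1/L\le\delta\le\varepsilon$.

*Case 1: $\kappa<1$.* The set $U_{\mathcal F}(\emptyset)$ has mass at least $m$, and $g(\mathcal F,R)\ge1$ whenever $R$ meets it. Hence
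$$\mathbb E[g(\mathcal F,R)]\ge1-e^{-m}\ge\frac m{1+m}=\frac{\kappa}{\delta+\kappa}\ge(1-\varepsilon)\kappa.$$

From now on $\kappa\ge1$. Then $1\le\kappa\le m\le n$, and $H\ge\kappa L\ge L$. It suffices to prove that $\Pr[g(\mathcal G,R)\le\kappa]\le\varepsilon$.

By Jensen's inequality,
$$Z_{\mathcal F}(\emptyset)=\mathbb E\Big[\sum_{J\in\mathcal F,\ J\subseteq R}\lambda^{|J|}\Big]\ge\lambda^m=e^H.$$
Since $\ln(n/m)\le L$ and $\lambda/\delta\le L^2$, for large $L$ we have
$$Q(n)=\kappa\Big(\ln\frac nm+\ln\frac{e\lambda}{\delta}\Big)\le\kappa(L+1+2\ln L)\le(1+\varepsilon)\kappa L\le(1-\varepsilon)H.\tag{2}$$
Lemma 2.3 now gives
$$Z_{\mathcal G_1}(B)\ge e^{\varepsilon H}\qquad\text{for every small }B\in\mathcal G_1.\tag{3}$$

*Case 2: the construction returns $\mathcal G_1$.* By Lemma 2.4 with $a=H$, and by (2), the failure probability is at most $e^{-\varepsilon H}\le e^{-\varepsilon L}$. This is at most $\varepsilon$ for large $L$.

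*Case 3: the construction returns $\mathcal G_2$.* The family $\mathcal H$ is downward-closed and is contained in $\mathcal F$. Its union is $U_{\mathcal G_1}(B_0)$, so its mass is less than $H$. By (3), we have $Z_{\mathcal H}(\emptyset)=Z_{\mathcal G_1}(B_0)\ge e^{\varepsilon H}$.

Since $H/\kappa\le2L$, for large $L$,
$$Q(H)\le\kappa\ln(2eL^2)\le3\kappa\ln L\le\varepsilon H/2.$$
By Lemma 2.3, every small $B\in\mathcal G_2$ has $Z_{\mathcal G_2}(B)\ge e^{\varepsilon H/2}$. Inequality (1) then gives
$$p(U_{\mathcal G_2}(B))\ge\frac{\varepsilon H}{2\lambda}\ge\frac{\varepsilon\kappa L^{\varepsilon}}{2}.$$
By Lemma 2.4 with $M=H$, the failure probability is at most $\exp\big(-\kappa(\varepsilon L^\varepsilon/2-3\ln L)\big)$. Since $\kappa\ge1$, this is at most $\varepsilon$ for large $L$. $\square$

Taking $L=\ln n$ and letting $\varepsilon$ tend to zero slowly gives the following.

**Theorem 2.5.** *For binary values and every downward-closed $\mathcal F$, some greedy algorithm has competitive ratio $(1-o(1))\frac{\ln\ln n}{\ln n}$ against the almighty adversary.*

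The instance of Babaioff, Immorlica and Kleinberg shows that the constant cannot be improved. We recall the calculation.

**Theorem 2.6** ([BIK07]). *For binary values, no algorithm has a competitive ratio better than $(1+o(1))\frac{\ln\ln n}{\ln n}$, even for a fixed, known order.*

*Proof.* Fix $\varepsilon>0$ and take $\lfloor n/s\rfloor$ disjoint groups of $s=\lfloor(1-\varepsilon)\ln n/\ln\ln n\rfloor$ agents. A set is feasible if it lies within one group. Each value equals $1$ with probability $1/\ln n$.

A group consists entirely of ones with probability at least $n^{-(1-\varepsilon)}$, so $\mathrm{OPT}=(1-o(1))s$. An online algorithm is confined to one group by its first acceptance, so it obtains at most $1+s/\ln n=1+o(1)$. $\square$

## 3 Prophet Inequalities for General Values

### 3.1 Single-Threshold Algorithm

Agents $i$ with $\{i\}\notin\mathcal F$ can never be served, so we set their values to zero. For $\tau>0$, let $R_\tau=\{i:v_i>\tau\}$, and define
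$$c(\tau,\mathcal G)=\tau\,\mathbb E[g(\mathcal G,R_\tau)]+\sum_{i:\{i\}\in\mathcal G}\mathbb E[(v_i-\tau)^+]\cdot\Pr[v_j\le\tau\text{ for all }j\ne i].$$

The greedy algorithm $(\tau,\mathcal G)$ obtains at least $c(\tau,\mathcal G)$ against the almighty adversary. Indeed, it collects at least $\tau$ from each accepted agent. Moreover, if $i$ is the only agent above the threshold and $\{i\}\in\mathcal G$, then $i$ is accepted in every order.

Let
$$\Phi(n,r)=\ln n\cdot\ln(2r)-\tfrac12\ln^2 r.$$
This function increases with $r$ for $r\le n$. For constant $\theta\in(0,1]$ we have $\Phi(n,n^\theta)=(\theta-\theta^2/2+o(1))\ln^2n$.

**Theorem 3.1.** *For every instance of rank $r$, there are $\tau$ and $\mathcal G$ such that*
$$c(\tau,\mathcal G)\ \ge\ (1-o(1))\,\frac{\ln\ln n}{\Phi(n,r)}\cdot\mathrm{OPT}.$$
*In particular, some greedy algorithm has competitive ratio $(2-o(1))\frac{\ln\ln n}{\ln^2n}$ against the almighty adversary.*

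*Proof.* Assume $\mathrm{OPT}>0$, and let $A=\sup_{\tau,\mathcal G}c(\tau,\mathcal G)$, so that $0<A\le\mathrm{OPT}$. Write $\ell=\ln n$, and fix $\varepsilon\in(0,1/5)$. Let $m(\tau)\le r$ be the expected size of a largest feasible subset of $R_\tau$. We first establish three facts about this function.

First, $\sum_{i\in S}v_i=\int_0^\infty|S\cap R_\tau|\,d\tau$ for every $S$. Hence
$$\mathrm{OPT}\le\int_0^\infty m(\tau)\,d\tau.\tag{4}$$

Second, apply Theorem 2.1 to $R_\tau$ with $L(\tau)=\varepsilon\ell+\ln\frac n{\max\{m(\tau),1\}}$. For large $n$ we have $L(\tau)\ge L_0$ and $\ln L(\tau)\ge(1-\varepsilon)\ln\ell$. Therefore,
$$m(\tau)\le\frac{A}{\tau}\cdot C\,L(\tau),\qquad\text{where }C=\frac1{(1-5\varepsilon)\ln\ell}.\tag{5}$$

Third, use the threshold $2A$ with the family of feasible sets of size at most one, as in [SC84]. Let $P=\Pr[R_{2A}\neq\emptyset]$ and $X=\sum_i\mathbb E[(v_i-2A)^+]$. By the definition of $A$, we have $A\ge2AP+(1-P)X$. This implies $P\le1/2$ and $X\le A$. Since $m(\tau)\le\sum_i\Pr[v_i>\tau]$,
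$$\int_{2A}^\infty m(\tau)\,d\tau\le X\le A.\tag{6}$$

We now bound the integral in (4). The range $\tau\le A/r$ contributes at most $A$, and so does the range $\tau\ge2A$. In between, write $\tau=Ae^{-u}$ with $u\in[-\ln2,\ln r]$. Either $m(\tau)\le e^u$, or $L(\tau)\le(1+\varepsilon)\ell-u^+$. By (5), in both cases
$$\tau\,m(\tau)\le A\Big(1+C\big((1+\varepsilon)\ell-u^+\big)\Big).$$
Integrating over $u$ gives
$$\mathrm{OPT}\le A\Big(2+\ln(2r)+C\big(\Phi(n,r)+\varepsilon\ell\ln(2r)\big)\Big).$$
Finally, $\Phi(n,r)\ge\ell\ln(2r)/2$. Hence $2+\ln(2r)=o(\Phi(n,r)/\ln\ell)$, and
$$\mathrm{OPT}\le\Big(\frac{1+2\varepsilon}{1-5\varepsilon}+o(1)\Big)\frac{\Phi(n,r)}{\ln\ell}\cdot A.$$
Letting $\varepsilon$ tend to zero slowly proves the theorem. $\square$

### 3.2 Subadditive Objectives

We return to the setting of Section 2, in which agents produce outcomes. The reward of an accepted set $S$ is now $f(S)$, where $f$ is a monotone subadditive function with $f(\emptyset)=0$. The benchmark is $\mathbb E[\max\{f(J):J\in\mathcal F,\ J\subseteq R\}]$. A greedy algorithm accepts an outcome whenever the accepted set remains in its family $\mathcal G$.

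**Theorem 3.2.** *For every monotone subadditive objective, some greedy algorithm has competitive ratio $(1-o(1))\ln\ln n/\Phi(n,r)$ against the almighty adversary. Here $n$ is the number of agents, whatever the number of outcomes.*

*Proof.* For $\tau>0$, define the downward-closed family
$$\mathcal F_\tau=\{J\in\mathcal F: f(K)>\tau|K|\text{ for every non-empty }K\subseteq J\}.$$
Let $m(\tau)$ be the expected size of a largest member of $\mathcal F_\tau$ inside $R$. Let $A$ be the best expected reward of a greedy algorithm against the almighty adversary. It suffices to verify (4), (5) and (6).

For (4), take a feasible $J_1\subseteq R$. As long as $J_k\ne\emptyset$, choose a non-empty $K_k\subseteq J_k$ that minimizes $\tau_k=f(K_k)/|K_k|$, and set $J_{k+1}=J_k\setminus K_k$. With $\tau_0=0$, the sequence $\tau_k$ is non-decreasing, and $J_k\in\mathcal F_\tau$ for all $\tau<\tau_k$. By subadditivity,
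$$f(J_1)\le\sum_k\tau_k|K_k|=\sum_k(\tau_k-\tau_{k-1})|J_k|\le\int_0^\infty\max\{|J|:J\in\mathcal F_\tau,\ J\subseteq R\}\,d\tau.$$
Taking expectations gives (4).

For (5), apply Theorem 2.1 to $\mathcal F_\tau$. Every $S\in\mathcal F_\tau$ satisfies $f(S)\ge\tau|S|$.

For (6), let $v_i=f(\{e\})$ if agent $i$ produces an outcome $e$ with $\{e\}\in\mathcal F$, and let $v_i=0$ otherwise. These values are independent, and $m(\tau)\le\sum_i\Pr[v_i>\tau]$. The earlier argument applies to the members of $\mathcal F_{2A}$ of size at most one. $\square$

### 3.3 An Instance with Many Scales

We next show that Theorem 3.1 is tight for every polynomial rank.

**Theorem 3.3.** *For every constant $\theta\in(0,1]$, there are instances with $n$ agents, rank at most $n^\theta$ and a fixed, known order, on which no algorithm has a competitive ratio better than*
$$\frac{1+o(1)}{\theta-\theta^2/2}\cdot\frac{\ln\ln n}{\ln^2n}.$$

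Fix $\varepsilon\in(0,\theta/4)$ and let $n$ be large. In this subsection, asymptotic notation in $n$ may depend on $\varepsilon$. Set
$$\ell=\ln n,\qquad\gamma=-\ln(1-\varepsilon),\qquad T=\lfloor(\theta-2\varepsilon)\ell/\gamma\rfloor,\qquad\Delta=\lceil3\ln\ell/\gamma\rceil.$$
Let $D$ be a power of two in $[\ell^2,2\ell^2]$, and let $p=\ell^{-1-\varepsilon}/D$. For each *layer* $j\in[T]$, set
$$w_j=\frac{(1-\varepsilon)^j}{\ell^2},\quad\beta_j=(1-\varepsilon)\ell-j\gamma,\quad H_j=\frac{\varepsilon\beta_j}{w_j},\quad d_j=\Big\lfloor\frac{H_j}{\ln2}\Big\rfloor,\quad s_j=\Big\lfloor\frac{(1-2\varepsilon)H_j}{\ln\ell}\Big\rfloor.$$
Note that $\varepsilon\ell\le\beta_j\le\ell$ and $H_j\ge\varepsilon^2\ell^3$.

Layer $j$ has $s_j$ *positions* $(j,x)$, each of weight $w_j$. Its total weight is $s_jw_j\le\ell$. Summing the arithmetic progression $\beta_j$, the total weight of all positions is
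$$W=\sum_js_jw_j=\big(\theta-\theta^2/2-O(\varepsilon)\big)\frac{\ell^2}{\ln\ell}\ \le\ \ell^2,\tag{7}$$
where the constant in $O(\varepsilon)$ is absolute.

**Plans.** A *plan* assigns to every layer $j$ a label $t_j\in\mathbb F_2^{d_j}$ and a vector $a_j\in[D]^{s_j}$. Let $y_j$ be the bit string that lists $(t_i,a_i)$ for all $i\le j-\Delta$. Its length satisfies
$$|y_j|\le5\sum_{i\le j-\Delta}H_i\le\frac{5\ell(1-\varepsilon)^\Delta}{w_j}\le\frac5{\ell^2w_j}.\tag{8}$$

For each position $(j,x)$, we draw the following independent uniform matrices over $\mathbb F_2$:
- a matrix $N_{j,x}$ with $\lceil1+4\log_2\ell\rceil$ rows and $|y_j|$ columns;
- for each layer $i$ with $j-\Delta<i\le j$, a matrix $M_{j,x,i}$ with $\lceil w_jd_i+4\log_2\ell\rceil$ rows and $d_i$ columns.

The *signature* of a plan at $(j,x)$ is the concatenation of $N_{j,x}y_j$ and all the vectors $M_{j,x,i}t_i$.

**The instance.** There is an agent $(j,x,\sigma,a)$ for every position $(j,x)$, every bit string $\sigma$ of the signature's length, and every $a\in[D]$. She is *active* with probability $p$, in which case her value is $w_j$. Otherwise her value is zero.

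At each position, a plan selects the agent whose string is the plan's signature there and whose last coordinate is $a_j(x)$. A set is feasible if some plan selects all of its agents. The layers arrive in the order $T,T-1,\dots,1$.

The rank is $\sum_js_j\le T\ell/w_T\le n^\theta$. To count the agents, observe that
$$w_j\sum_{j-\Delta<i\le j}H_i=\sum_{j-\Delta<i\le j}\varepsilon(1-\varepsilon)^{j-i}\beta_i\le\beta_j+\Delta\gamma.$$
So a position in layer $j$ has at most $\exp(\beta_j+O(\ln^2\ell))$ strings $\sigma$. Also, $\ln(s_jD)\le j\gamma+O(\ln\ell)$. Each layer therefore has at most $\exp((1-\varepsilon)\ell+O(\ln^2\ell))$ agents, and the total is at most $n$. We pad with agents of value zero.

**Lemma 3.4.** *With probability $1-o(1)$ over the matrices, the following hold.*

*(a) For every $i$ and all $t_i\ne t_i'$, the positions $(j,x)$ with $i\le j<i+\Delta$ and $M_{j,x,i}t_i=M_{j,x,i}t_i'$ have total weight less than $1+\varepsilon$.*

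*(b) For every $j$ and all $y_j\ne y_j'$, the positions $(j,x)$ with $N_{j,x}y_j=N_{j,x}y_j'$ have total weight less than $\ell^{-3/2}$.*

*Proof.* Let $\xi>0$, and consider positions of total weight at most $\ell^2$. Suppose that a position of weight $u$ has an independent uniform matrix with $d$ columns and at least $\xi u+4\log_2\ell$ rows. For a fixed non-zero $z\in\mathbb F_2^d$, let $Y$ be the total weight of the positions whose matrix maps $z$ to zero. Using $2^y-1\le y2^y\ln2$, and taking the product over positions,
$$\mathbb E[2^{\xi Y}]\le\prod\big(1+\ell^{-4}\xi u\ln2\big)\le2^{\xi/\ell^2}.$$
By Markov's inequality and a union bound, some non-zero $z$ has $Y\ge h$ with probability at most $2^{d-\xi h+\xi/\ell^2}$.

For (a), take $d=\xi=d_i$ and $h=1+\varepsilon$. The bound is at most $2^{-\varepsilon d_i/2}$.

For (b), take $d=|y_j|$, $\xi=1/w_j\ge\ell^2$ and $h=\ell^{-3/2}$. By (8), the bound is at most $2^{-\sqrt\ell/2}$.

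Both bounds are $o(1/T)$, so a union bound over the layers completes the proof. $\square$

**Lemma 3.5.** *With probability $1-o(1)$ over the matrices and the values, some plan selects only active agents.*

*Proof.* We choose $(t_j,a_j)$ for $j=1,\dots,T$ in turn, using only the matrices and values of layers $1,\dots,j$.

At step $j$, condition on the earlier layers and on all matrices of layer $j$ except the matrices $M_{j,x,j}$. The signature at $(j,x)$ is then known, except for its block $z=M_{j,x,j}t_j$. This block has $b$ bits, where $2^b\ge n^{\varepsilon^2}/2$.

Call $z$ *good* at $x$ if one of the $D$ agents with the resulting signature is active. These events are independent, and each has probability at least $pD/2$. By the Chernoff bound, with probability $1-o(1/T)$, at every $x$ at least a $pD/4$ fraction of the blocks are good. Condition on values for which this holds.

Now draw the matrices $M_{j,x,j}$. Every non-zero label is good at all positions with the same probability $\pi$, where
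$$\pi\ge(pD/4)^{s_j}\ge\ell^{-(1+2\varepsilon)s_j}\ge e^{-(1-4\varepsilon^2)H_j}.$$
Distinct non-zero labels are linearly independent over $\mathbb F_2$, so these events are pairwise independent. By Chebyshev's inequality, none of them occurs with probability at most
$$\frac1{(2^{d_j}-1)\pi}\le4e^{-4\varepsilon^2H_j}=o(1/T).$$
Otherwise we take a label that is good everywhere, and let $a_j$ point to active agents. A union bound over $j$ completes the proof. $\square$

*Proof of Theorem 3.3.* By Lemmas 3.4 and 3.5, we can fix matrices that satisfy (a) and (b) and for which $\mathrm{OPT}\ge(1-o(1))W$.

Consider any online algorithm. We may assume that it accepts only active agents. The accepted agents occupy distinct positions, so its reward is the total weight of these positions. Call a plan *consistent* if it selects all the agents accepted so far.

Suppose that at some moment the accepted weight within a single layer first reaches $\ell^{-3/2}$, and let $j$ be this layer. The reward from layers above $j$, or the entire reward if there is no such moment, is at most $T\ell^{-3/2}=o(1)$.

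From this moment on, by (b), all consistent plans have the same $y_j$. They therefore select the same agents in all layers $i\le j-\Delta$. These agents have not arrived yet, so their expected total value is at most $pW=o(1)$.

It remains to consider the layers in $(j-\Delta,j]$. Suppose that their total accepted weight first reaches $1+\varepsilon$ while layer $j'$ is arriving. Up to and including that moment, they contribute at most $1+\varepsilon+\ell^{-2}$. If there is no such moment, they contribute less than $1+\varepsilon$.

For each $i\in(j-\Delta,j']$, the positions accepted in these layers lie in layers $i,\dots,i+\Delta-1$. By (a), all consistent plans have the same $t_i$. These labels, together with $y_j$, determine every signature in the layers $(j-\Delta,j']$. So at most $D$ agents per position can still be accepted there. Those among them who have not arrived have expected total value at most
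$$pD\cdot\Delta\ell=\Delta\ell^{-\varepsilon}=o(1).$$

The expected reward is thus at most $1+\varepsilon+o(1)$. Comparing with (7) and letting $\varepsilon$ tend to zero slowly proves the theorem. $\square$

## 4 Implications to Mechanism Design

We now let the agents be buyers with private values and quasi-linear utilities. The seller fixes a price $P_i$ for every buyer and a downward-closed family $\mathcal G\subseteq\mathcal F$. An arriving buyer is offered service at her price if the served set would remain in $\mathcal G$. We assume that an indifferent buyer declines. The order may depend on the values in any way. Let $\rho=(1-o(1))\ln\ln n/\Phi(n,r)$ be the ratio of Theorem 3.1.

**Welfare maximization**

**Theorem 4.1.** *For every downward-closed environment, there is a truthful posted-price mechanism with one anonymous price that obtains at least a fraction $\rho$ of the optimal expected welfare, under every value-dependent arrival order.*

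*Proof.* Take $(\tau,\mathcal G)$ from Theorem 3.1, and set $P_i=\tau$ for all $i$.

(truthfulness) Each buyer receives at most one offer, at a price that she cannot affect. Buying exactly when $v_i>P_i$ is therefore dominant.

(competitive ratio) Under this behavior, the mechanism serves the same buyers as the greedy algorithm $(\tau,\mathcal G)$. $\square$

**Revenue maximization**

Suppose that $v_i$ has a regular distribution $F_i$, with a positive density $f_i$ on an interval. That is, the virtual value $\varphi_i(v)=v-(1-F_i(v))/f_i(v)$ is non-decreasing. We use two facts due to Myerson [Mye81]. The optimal expected revenue is $\mathbb E[\max_{S\in\mathcal F}\sum_{i\in S}\varphi_i(v_i)^+]$. Also, for every $P$ in the support, $\mathbb E[\varphi_i(v_i)\mathbf 1_{v_i>P}]=P\cdot\Pr[v_i>P]$.

**Theorem 4.2.** *For every downward-closed environment with independent regular values, there is a truthful posted-price mechanism that obtains at least a fraction $\rho$ of the optimal expected revenue, under every value-dependent arrival order.*

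*Proof.* Apply Theorem 3.1 to the values $\varphi_i(v_i)^+$, obtaining $(\tau,\mathcal G)$. Set $P_i=\inf\{v:\varphi_i(v)>\tau\}$. If this set is empty, buyer $i$ receives no offer.

(truthfulness) The argument is the same as in Theorem 4.1.

(competitive ratio) Almost surely, $v_i>P_i$ exactly when $\varphi_i(v_i)>\tau$. The mechanism therefore serves the same buyers as the greedy algorithm on the virtual values. Since $\varphi_i(v)\le v$, every price is at least $\tau$.

If $i$ is the only buyer above her price and $\{i\}\in\mathcal G$, then she is served in every order, and she pays an additional $P_i-\tau$. By Myerson's identity,
$$(P_i-\tau)\Pr[v_i>P_i]=\mathbb E[(\varphi_i(v_i)-\tau)^+].$$
The expected revenue is thus at least $c(\tau,\mathcal G)$, computed for the values $\varphi_i(v_i)^+$. By Theorem 3.1, this is at least a fraction $\rho$ of the optimal revenue. $\square$

## References

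[ABELS96] A. Albanese, J. Blömer, J. Edmonds, M. Luby, M. Sudan. Priority encoding transmission. *IEEE Transactions on Information Theory*, 1996.

[ABHM26] H. Abdi, K. Banihashem, M. Hajiaghayi, D. Mittal. Optimal matroid prophets against almighty adversaries and delegation. arXiv:2611.30933, 2026.

[BD21] C. Bechtel, S. Dughmi. Delegated stochastic probing. *ITCS*, 2021.

[BIK07] M. Babaioff, N. Immorlica, R. Kleinberg. Matroids, secretary problems, and online mechanisms. *SODA*, 2007.

[BMS15] J. Balogh, R. Morris, W. Samotij. Independent sets in hypergraphs. *Journal of the AMS*, 2015.

[CHMS10] S. Chawla, J. Hartline, D. Malec, B. Sivan. Multi-parameter mechanism design and sequential posted pricing. *STOC*, 2010.

[Dob07] S. Dobzinski. Two randomized mechanisms for combinatorial auctions. *APPROX*, 2007.

[FSZ16] M. Feldman, O. Svensson, R. Zenklusen. Online contention resolution schemes. *SODA*, 2016.

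[KP26] S. Kalantarzadeh, K. Pashkovich. Simple and almost non-adaptive 1/2-approximation for matroid prophet inequalities. arXiv:2607.20269, 2026.

[KS77] U. Krengel, L. Sucheston. Semiamarts and finite values. *Bulletin of the AMS*, 1977.

[KW82] D. Kleitman, K. Winston. On the number of graphs without 4-cycles. *Discrete Mathematics*, 1982.

[KW12] R. Kleinberg, S. M. Weinberg. Matroid prophet inequalities. *STOC*, 2012.

[Mye81] R. Myerson. Optimal auction design. *Mathematics of Operations Research*, 1981.

[RS17] A. Rubinstein, S. Singla. Combinatorial prophet inequalities. *SODA*, 2017.

[RS26] A. Rubinstein, S. Singla. Secretary, prophet, and stochastic probing via big-decisions-first. arXiv:2604.00437, 2026.

[Rub16] A. Rubinstein. Beyond matroids: secretary problem and prophet inequality with general constraints. *STOC*, 2016.

[SC84] E. Samuel-Cahn. Comparison of threshold stop rules and maximum for independent nonnegative random variables. *Annals of Probability*, 1984.

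[ST15] D. Saxton, A. Thomason. Hypergraph containers. *Inventiones Mathematicae*, 2015.

[Zha26] H. Zhang. Tight bounds for downward-closed prophet and secretary problems. arXiv:2611.16880, 2026.
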